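\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defin}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}

\begin{document}
\title{Every Homogeneous Coupling of Brownian Webs Is a Marking,\\ with Applications to Dynamical Universality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Newman, Ravishankar and Schertzer constructed the dynamical Brownian web (DyBW) and the Brownian net by modifying the Brownian web (BW) at a Poisson set of its $(1,2)$ points. We prove that this is the only homogeneous way to modify the web. Consider any finite family of Brownian webs whose joint law is translation invariant and which is independent over disjoint time intervals. We show that, up to spatial shifts, it splits into independent classes, each of which is a Poissonian marking of the $(1,2)$ points of a single web. A class is described by a unique measure on sign patterns, which plays the role of a L\'evy measure. It follows that the DyBW is the only homogeneous Markov dynamics on the BW, and that the noise of the BW has no nontrivial invariant factor. We then deduce dynamical universality from static universality. For discrete models that converge to the BW and are local in time, resampling the randomness can only produce the two-time laws of the DyBW, and resampling a fraction $N^{-1+\epsilon}$ destroys all correlation at scale $N$. For local non-crossing models satisfying two standard static estimates, the whole dynamics converges to the DyBW on the time scale $1/N$. This includes the directed spanning forest.
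\end{abstract}

\section{Introduction}

In \cite{NRS10}, Newman, Ravishankar and Schertzer showed that the arrows of the discrete web survive in the Brownian web (BW) as the left or right parities of its $(1,2)$ points. By switching a Poisson set of parities they constructed the dynamical Brownian web (DyBW), which had been proposed in \cite{HW09a,FNRS09}. By branching at the same set they recovered the Brownian net of Sun and Swart \cite{SS08}. Schertzer, Sun and Swart \cite{SSS14} later built the Howitt--Warren flows in the same way. All these constructions imitate nearest neighbor arrows. A general model in the universality class of the BW has no such arrows, and it can be perturbed in infinitely many ways. One may therefore ask whether other perturbations lead to other continuum objects.

The main purpose of this paper is to prove that they do not. Theorem \ref{main} classifies all couplings of Brownian webs that are translation invariant and independent over disjoint time intervals. Apart from independent couplings and spatial shifts, every one of them is a marking of $(1,2)$ points. No independence in space is assumed; it is part of the conclusion.

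The classification reduces the scaling limit of a perturbed model to the computation of a few numbers. We use it to prove that the DyBW is the scaling limit of the resampling dynamics for a general class of planar models (Theorem \ref{dyn}), and to give a convergence criterion for arrays of random monotone maps (Theorem \ref{array}).

Similar dynamics have been constructed for critical percolation \cite{GPS18} and for the directed landscape \cite{Bh26}. We do not know of a corresponding classification for those objects. Our strategy, a soft characterization followed by convergence theorems, is in the spirit of the work of Dauvergne and Zhang \cite{DZ24} on the directed landscape.

\subsection{Arrows, Patterns and Couplings}

{\bf Coupled discrete webs.} Take several discrete webs on the same lattice, indexed by a finite set $I$. Each site carries a \emph{pattern} $\sigma\in\{-,+\}^I$, which lists the directions of its arrows in the different webs. Suppose the patterns are i.i.d., and that a nonconstant pattern $\sigma$ has probability about $\Theta(\sigma)/N$. At spatial scale $N$ the webs then differ only through the nonconstant patterns that sit at macroscopic $(1,2)$ points. The dynamical discrete web, the left and right boundaries of the discrete net, and random walks in a common random environment are all of this form.

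{\bf The continuum question.} Now suppose we are only given several Brownian webs on one probability space. It is not clear that they have anything to do with patterns. Their paths could be partly correlated at a distance. Three webs could be pairwise independent without being independent, as happens for discrete webs when the third arrow is the product of the first two. The rate of switching at a $(1,2)$ point could depend on the fine geometry of the web around it. We rule out each of these possibilities. The last one is excluded by Lemma \ref{germ}, which says that parity is the only local information carried by a typical $(1,2)$ point.

{\bf Earlier work.} Howitt and Warren introduced sticky pairs of webs \cite{HW09a}. They also constructed exchangeable families of sticky Brownian motions from a martingale problem with prescribed splitting rates \cite{HW09b}. Markings with unequal left and right intensities, and with labels attached to the marks, appear in \cite{SSS14}. We use these constructions; our contribution is the converse. Couplings that are independent over disjoint time intervals are joinings of noises in the sense of Tsirelson \cite{Ts04}. Deducing the absence of factors from a classification of self-joinings is a standard idea in ergodic theory \cite{dJR87}.

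\subsection{Dynamics for Other Models}

Convergence to the BW is known for many models. Examples are non-simple coalescing walks \cite{NRS05}, drainage networks \cite{CFD09} and the directed spanning forest \cite{CSST21}. Much less is known about their dynamics. Ravishankar and Saha \cite{RS22} proved that the dynamical discrete web converges to the DyBW. Schertzer and Sun \cite{ScS19} obtained a sticky pair of webs by perturbing the parameter of supercritical oriented percolation. Each of these proofs analyzes the joint motion of perturbed and unperturbed paths in one specific model. The hypotheses of our Theorems \ref{pair} and \ref{dyn} concern only the static model.

\subsection{Outline of the Paper}

Section \ref{web} reviews the BW and the switching of $(1,2)$ points. Section \ref{coup} states the classification and its consequences in the continuum. Section \ref{disc} states the results on discrete models. All proofs are in Section \ref{proofs}.

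\section{The Brownian Web}\label{web}

\subsection{Forward Paths, Dual Paths and Local Time}

All webs have unit diffusion constant and may have a drift $\beta$; see \cite{TW98,FINR04}. A web $\W$ is \emph{standard} if $\beta=0$. From a deterministic point there is almost surely a unique forward path $B$ and a unique dual path $\hat B$. Given $\hat B$, the path $B$ is an independent Brownian motion reflected off $\hat B$ in the sense of Skorohod \cite{STW00}.

The $(1,2)$ points are those through which both a forward and a dual path pass. Such a point has parity $-$ if the incoming path continues along the left outgoing path, and parity $+$ otherwise. A \emph{contact set} is a set $B\cap\hat B$, where both paths have rational starting points. The contact sets cover all $(1,2)$ points. Almost surely no two $(1,2)$ points have the same time coordinate \cite[Section 3.1]{NRS10}.

The \emph{local time measure} $\ell$ is the measure on $(1,2)$ points that agrees, on each contact set, with the pushing term of the Skorohod reflection. It is $\sqrt2$ times the measure $\mathcal L$ of \cite{NRS10}. Its restrictions to the two parities are written $\ell_-$ and $\ell_+$.

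\subsection{Switching}

To \emph{switch} a $(1,2)$ point is to reverse its parity. We use the following known results.

\begin{prop}\label{known}
Given a web $\W$ with drift $\beta$, let $S$ be a Poisson set with intensity $c_-\ell_-+c_+\ell_+$.
\begin{enumerate}
\item[(a)] If finite sets $\Delta_n$ increase to $S$, the webs obtained by switching $\Delta_n$ converge almost surely. The limit $\W^S$ does not depend on the sequence, and it is a Brownian web with drift $\beta+c_--c_+$.
\item[(b)] Fix a starting point and a later time $t$. Almost surely there is a finite set $S_0\subset S$ such that, when a subset $S'$ of $S$ is switched, the position at time $t$ of the path from that point depends only on $S'\cap S_0$.
\item[(c)] Let $\W$ be standard and let $S(s)$, $s\ge0$, come from a Poisson process with intensity $\ell\otimes ds$. Then $\W(s)=\W^{S(s)}$ is a stationary, reversible Markov process. This is the DyBW.
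\end{enumerate}
\end{prop}

Part (a) is \cite[Theorem 3.5]{SSS14}, and the case $c_-=c_+$ is in \cite[Section 6]{NRS10}. Part (c) is \cite[Theorem 6.2]{NRS10}. Part (b) is the local finiteness of relevant separation points \cite{SSS09}, as used in \cite[Section 7.7.5]{NRS10}.

Two properties of finite switchings pass to the limit. First, the paths of $\W^S$ during a time interval are determined by $\W$ and $S$ during that interval. Second, turning parities from $-$ to $+$ moves paths to the right.

\section{Homogeneous Couplings}\label{coup}

\subsection{Markings with Patterns}

Let $(\W^i)_{i\in I}$ be Brownian webs on one probability space. Let $\F_{s,t}$ be the $\sigma$-field generated by their paths from deterministic points with time coordinate at least $s$, run until time $t$.

\begin{defin}
The family $(\W^i)_{i\in I}$ is a \emph{homogeneous coupling} if
\begin{enumerate}
\item[(H1)] its law is invariant under translations of $\R^2$, and
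\item[(H2)] the $\sigma$-fields $\F_{t_{k-1},t_k}$ are independent whenever $t_0<\dots<t_m$.
\end{enumerate}
\end{defin}

\begin{defin}
Let $I$ be finite and let $\Theta$ be a finite measure on the nonconstant patterns in $\{-,+\}^I$. Choose $r\in I$ and a web $\W^r$. Given $\W^r$, take a Poisson process of pairs $(z,\sigma)$ with intensity
$$\ell_-(dz)\,1_{\{\sigma_r=-\}}\Theta(d\sigma)+\ell_+(dz)\,1_{\{\sigma_r=+\}}\Theta(d\sigma).$$
Let $\W^i$ be obtained from $\W^r$ by switching the points whose pattern has $\sigma_i\ne\sigma_r$. The family $(\W^i)_{i\in I}$ is the \emph{marking with pattern measure} $\Theta$.
\end{defin}

A marking is a homogeneous coupling. By Proposition \ref{known}(a), its drifts satisfy
\begin{equation}\label{drift}
\beta_i-\beta_j=\Theta(\sigma_i=+,\sigma_j=-)-\Theta(\sigma_i=-,\sigma_j=+).
\end{equation}
The pattern measure can be read off from the paths $X^i$ that start at the origin.

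\begin{prop}[Splitting rates]\label{rates}
In a marking, for every nonempty $A\subset I$ and every $j\in I$,
\begin{equation}\label{rate}
\lim_{t\downarrow0}\frac1t\,\E\Big(\max_{a\in A}X^a_t-X^j_t\Big)^+
=\Theta\big(\sigma_j=-,\ \sigma_a=+\text{ for some }a\in A\big).
\end{equation}
These numbers determine $\Theta$.
\end{prop}

\subsection{The Classification}

\begin{teo}\label{main}
Let $(\W^i)_{i\in I}$ be a homogeneous coupling with $I$ finite. There are a partition of $I$ into classes and real numbers $d_i$ such that
\begin{enumerate}
\item[(a)] different classes are mutually independent, and
\item[(b)] within each class, the webs $\W^i$ shifted in space by $-d_i$ have the law of a marking.
\end{enumerate}
The partition, the differences $d_i-d_j$ within a class, and the pattern measures are unique.
\end{teo}

In particular, the law of a marking does not depend on the choice of $r$. The pattern measure of a subfamily is the projection of $\Theta$, with the constant patterns discarded. An infinite family is called homogeneous if its finite subfamilies are, and the theorem then describes all of its finite-dimensional laws.

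\begin{cor}\label{unique}
\begin{enumerate}
\item[(a)] Let $(\W^\tau)_{\tau\ge0}$ be a homogeneous coupling of standard webs that is a stationary Markov process in $\tau$ and is continuous in probability. There are $a\ge0$ and $v\in\R$ such that it has the law of the DyBW $\W(a\tau)$ shifted in space by $v\tau$.
\item[(b)] Let $(\W,\W')$ be a homogeneous coupling in which the path of $\W$ from the origin never lies to the right of that of $\W'$. Then $\W'$ is obtained by switching only points of parity $-$. Thus, if the drifts differ, the pair is up to a shear the left-right web that generates the Brownian net.
\item[(c)] Let $(\W^i)_{i\ge1}$ be an exchangeable homogeneous coupling that is not i.i.d. Then it is a marking, and there is a finite measure $\nu$ on $[0,1]$ such that, for $k,l\ge1$,
$$\Theta(\sigma_1=\dots=\sigma_k=+,\ \sigma_{k+1}=\dots=\sigma_{k+l}=-)=\int q^{k-1}(1-q)^{l-1}\,\nu(dq).$$
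\end{enumerate}
\end{cor}

The families in (c) are the sample webs of the Howitt--Warren flows \cite{SSS14}.

An \emph{invariant factor} of a standard web is a family of $\sigma$-fields $\G_{s,t}\subset\F_{s,t}$ that is covariant under translations of $\R^2$ and satisfies $\G_{s,u}=\G_{s,t}\vee\G_{t,u}$ for $s<t<u$.

\begin{cor}\label{simple}
An invariant factor of the Brownian web is either trivial or equal to $(\F_{s,t})$.
\end{cor}

\section{Scaling Limits of Discrete Models}\label{disc}

\subsection{Resampling Dynamics}

A \emph{model} consists of i.i.d.\ inputs $\omega=(\omega_w)_{w\in\Z^2}$, with values in a Polish space, and paths $X_{x,t}(u)$, $u\ge t$, one for each $(x,t)\in\Z^2$. The paths are functions of $\omega$, covariant under translations of $\Z^2$. We write $X=X_{0,0}$. The inputs with a given time coordinate form a \emph{row}. To view the model \emph{at scale} $N$ is to divide time by $N^2$ and space by $\varsigma N$, where $\varsigma>0$ is a fixed constant.

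We make two static assumptions.
\begin{enumerate}
\item[(U1)] At scale $N\to\infty$, any finite collection of paths whose starting points converge tends in law to coalescing standard Brownian motions.
\item[(U2)] For $s<t$ and $\delta>0$, a path at scale $N$ started at time $s$ and run until time $t$ is within $o(1)$, in probability, of a function of the rows in $[(s-\delta)N^2,(t+\delta)N^2]$.
\end{enumerate}

Resample each input independently at rate one, and let $\omega^\tau$ be the inputs at dynamical time $\tau$. Let $\W_N^\tau$ be the paths built from $\omega^\tau$, viewed at scale $N$. Convergence of several such systems means joint convergence of finite collections of paths. If the static model converges in the topology of \cite{FINR04}, the joint convergence holds in that topology too, because tightness is a property of the marginals. We write $(\W(0),\W(\infty))$ for an independent pair.

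\begin{teo}\label{pair}
Assume (U1) and (U2).
\begin{enumerate}
\item[(a)] For any choice of $\tau=\tau(N)$, every subsequential limit of $(\W_N^0,\W_N^\tau)$ has the law of $(\W(0),\W(s))$ for some $s\in[0,\infty]$.
\item[(b)] There is a sequence $\tau_N\le N^{-1+o(1)}$ such that $(\W_N^0,\W_N^{\tau_N})$ converges to $(\W(0),\W(1))$.
\item[(c)] If $\tau\ge N^{-1+\epsilon}$ for some $\epsilon>0$, the limit is an independent pair.
\end{enumerate}
\end{teo}

Paths may cross in Theorem \ref{pair}. For non-crossing models we obtain the whole process and its exact time scale. Call a model \emph{planar and local} if it satisfies the following conditions, with constants $C,\kappa>0$.
\begin{enumerate}
\item[(P1)] Paths are continuous and coalesce when they meet, and $X_{x,t}(t)$ is nondecreasing in $x$.
\item[(P2)] For $T\ge0$ and $r\ge1$, each statement below fails with probability at most $C(1+T)^Ce^{-r^\kappa}$.
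\begin{enumerate}
\item[(a)] $|X(0)|\le r$, and $|X(u)-X(u')|\le r$ whenever $u,u'\le T$ and $|u-u'|\le1$.
\item[(b)] $X|_{[0,T]}$ equals a certain function of the rows in $[-r,T+r]$.
\item[(c)] For a given $w$: if $w$ is at distance more than $r$ from the graph of $X|_{[0,T]}$, then resampling $\omega_w$ does not change $X|_{[0,T]}$.
\end{enumerate}
\item[(P3)] For $t\ge2$ and $y\ge0$,
$$\E X(t)^2\le Ct,\qquad \P\big(X_{y,0}(t)\ne X(t)\big)\le C\,(y+\log^Ct)\,t^{-1/2}.$$
\end{enumerate}
Note that (P2) implies (U2). Let $\Delta_w(t)$ be the change in $X(t)$ when $\omega_w$ is resampled, and put $\mathcal I(t)=\sum_w\E|\Delta_w(t)|$.

\begin{teo}\label{dyn}
For a planar and local model satisfying (U1), the limit $\iota=\lim_{t\to\infty}\mathcal I(t)/t$ exists and lies in $(0,\infty)$. The finite-dimensional distributions of
$$\big(\W_N^{\,2\varsigma s/(\iota N)}\big)_{s\ge0}$$
converge to those of the dynamical Brownian web $(\W(s))_{s\ge0}$.
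\end{teo}

In the \emph{directed spanning forest}, each point of a planar Poisson process is joined to the nearest point with a larger time coordinate. Let $\omega_w$ be the Poisson configuration in the unit square at $w$. Let $X_{x,t}$ follow the forest from the first edge that crosses the line at time $t$ to the right of $x$.

\begin{cor}\label{dsf}
When the unit squares are resampled, the directed spanning forest converges to the dynamical Brownian web in the sense of Theorem \ref{dyn}.
\end{cor}

\subsection{Arrays of Monotone Maps}

For each $N$, let $(\Phi^i_{N,t})_{i\in I}$, $t\in\Z$, be families of nondecreasing maps $\Z\to\Z$, with $I$ finite. The families are i.i.d.\ in $t$, and their joint law is invariant under spatial shifts. Paths of type $i$ are obtained by composing the maps $\Phi^i_{N,t}$. We write $\Phi^i$ for $\Phi^i_{N,0}$.

\begin{teo}\label{array}
Suppose that each type $i$ satisfies (U1), with a drift $\beta_i$ allowed in the limit. Suppose also that, uniformly in $N$, $\E\,\Phi^i(0)^2\le C$ and the paths of type $i$ from $0$ and $1$ are distinct at time $t$ with probability at most $Ct^{-1/2}$. If all the limits
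$$b(A,j)=\lim_{N\to\infty}\frac N\varsigma\,\E\Big(\max_{a\in A}\Phi^a(0)-\Phi^j(0)\Big)^+$$
exist and are finite, then the family converges to the marking whose splitting rates \eqref{rate} are $b(A,j)$.
\end{teo}

Ordered pairs of types give the left-right web, and exchangeable types give the sample webs of Howitt--Warren flows. The maps need not have finite range of dependence in space.

\section{Proofs}\label{proofs}

Subsection \ref{p-rates} computes the splitting rates of a marking. Subsection \ref{p-pairs} classifies couplings of two webs. Subsection \ref{p-germ} shows that a local intensity on $(1,2)$ points can depend only on parity. These results are combined in Subsection \ref{p-main}. The remaining subsections treat discrete models.

\subsection{Splitting Rates (Proof of Proposition \ref{rates})}\label{p-rates}

A shear $(x,t)\mapsto(x-\beta t,t)$ removes the drift of a web and preserves $\ell$, so we may assume that $\W^r$ is standard. Let $B$ be its path from the origin and $\hat B_y$ its dual path from $(y,t)$.

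If we integrate over $y$ with Lebesgue measure, $\hat B_y$ becomes a forward Brownian motion whose initial position has Lebesgue measure. Given $\hat B_y(0)=a>0$, the gap $\hat B_y-B$ is a reflected Brownian motion with diffusion constant $2$. The mass $\ell_-(B\cap\hat B_y)$ then has the law of $(\sqrt2M_t-a)^+$, where $M_t$ is the maximum of a standard Brownian motion on $[0,t]$. With $\lambda_t(a)=\E(\sqrt2M_t-a)^+$, we get
\begin{equation}\label{mass}
\int\E\,\ell_-(B\cap\hat B_y)\,dy=\int_0^\infty\lambda_t(a)\,da=\E M_t^2=t .
\end{equation}

Let $\theta$ denote the right side of \eqref{rate}. For the upper bound, add a web whose parity at a marked point is $\max_{a\in A\cup\{j\}}\sigma_a$. Its path from the origin lies to the right of every $X^a$, $a\in A\cup\{j\}$. By \eqref{drift}, its drift exceeds that of $X^j$ by $\theta$. Hence $\E(\max_AX^a_t-X^j_t)^+\le\theta t$.

For the lower bound, put $\epsilon=\sqrt t$. By Brownian scaling, the ratio in \eqref{rate} equals $\epsilon^{-1}\E(\max_AX^a_1-X^j_1)^+$, computed in the marking with measure $\epsilon\Theta$. Realize that marking by keeping each mark of the original one with probability $\epsilon$. Let $S_0$ be the finite set from Proposition \ref{known}(b). A given mark of $S_0$ is the only one kept in $S_0$ with probability $\epsilon(1-\epsilon)^{|S_0|-1}$. By Fatou's lemma, the lower limit is at least the expected sum, over all marks, of the value of $(\max_AX^a_1-X^j_1)^+$ when that mark alone is kept.

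For a mark $(z,\sigma)$ this value is $\delta(z)$ if $\sigma_j=-$ and $\sigma_a=+$ for some $a\in A$, and it is zero otherwise. Here $\delta(z)$ is the distance by which switching $z$ moves $B(1)$. It is the Lebesgue measure of $\{y:z\in B\cap\hat B_y\}$, with dual paths started at time $1$. By \eqref{mass} and symmetry, $\E\int\delta\,d\ell_\pm=1$. The expected sum is therefore $\theta$.

Finally, the numbers \eqref{rate} give $\Theta(\sigma_a=-\text{ for all }a\in A)$ for every nonempty $A$. These determine $\Theta$ by inclusion-exclusion. \qed

\subsection{Couplings of Two Webs}\label{p-pairs}

Let $(\W,\W')$ be a homogeneous coupling with drifts $\beta$ and $\beta'=\beta+\gamma$. By (H1) and (H2), paths from deterministic points are Brownian motions with drift in the joint filtration $\F_t=\F_{-\infty,t}$. Any finite collection of them is a Markov process. Let $X,X'$ be paths of $\W,\W'$. Then $Y=X'-X$ is itself a Markov process, and we write $\E_y$ when $Y_0=y$.

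\begin{lem}\label{bracket}
Either $\langle X,X'\rangle\equiv0$ for all starting points, or there is a single $d\in\R$ such that $\langle X,X'\rangle_t=\int_0^t1_{\{Y_u=d\}}du$ for all starting points.
\end{lem}

\begin{proof}
The bracket has an adapted density bounded by one. Let $b_n(y)=2^n\E_y\langle X,X'\rangle_{2^{-n}}$. Put $b(y)=\lim b_n(y)$ where the limit exists, and $b(y)=0$ elsewhere. By Lebesgue differentiation, the Markov property and bounded convergence, $b_n(Y_t)$ converges to the density at almost every time. So $d\langle X,X'\rangle_t=b(Y_t)\,dt$.

Fix distinct $y_1,\dots,y_m$. Start $X'$ at $0$, and start paths $X_k$ of $\W$ at $-y_k$. Let $U'$ and $U_k$ be their increments over $[0,2^{-n}]$, centered and scaled to unit variance. Paths of one web are independent until they meet, so the $U_k$ are asymptotically orthonormal. Also $\E[U_kU']=b_n(y_k)$. Bessel's inequality gives $\sum_kb(y_k)^2\le1$. Hence $b$ vanishes outside a countable set, and $b=1$ at no more than one point.

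By the occupation formula, $\int1_{\{Y_u=y\}}d\langle Y\rangle_u=0$ for each $y$. Since $d\langle Y\rangle_u=2(1-b(Y_u))\,du$, the process $Y$ spends no time at $y$ unless $b(y)=1$.
\end{proof}

\begin{lem}\label{loctime}
The limit $c=\lim_{t\downarrow0}t^{-1}\E_0Y_t^+$ exists in $[0,\infty]$. If $c=\infty$, then $Y$ spends no time at $0$. If $c<\infty$, then $c\ge\gamma$, and
\begin{equation}\label{mp}
\langle X,X'\rangle_t=\int_0^t1_{\{Y_u=0\}}du,\qquad
Y_t^+-\int_0^t\big(\gamma1_{\{Y_u>0\}}+c1_{\{Y_u=0\}}\big)du\ \text{ is a martingale.}
\end{equation}
\end{lem}

\begin{proof}
Let $h(s)=\E_0Y_s^+$. Two paths of $\W'$ started at distance $|y|$ stay ordered, and their mean distance stays $|y|$. Compare $X'$ with the path of $\W'$ that starts at $X_0$. This gives the upper bound below, and Jensen's inequality gives the lower bound:
\begin{equation}\label{sub}
-|\gamma|s\le\E_yY_s^+-y^+\le h(s).
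\end{equation}
By the Markov property $h$ is subadditive. So $h(s)/s$ tends to $c=\sup_sh(s)/s$ as $s\downarrow0$.

Put $G_s(y)=(\E_yY_s^+-y^+)/s$. The Markov property also gives
\begin{equation}\label{dynkin}
\E_y\int_0^tG_s(Y_u)\,du=\frac1s\int_t^{t+s}\E_yY_u^+\,du-\frac1s\int_0^s\E_yY_u^+\,du .
\end{equation}
The right side tends to $\E_yY_t^+-y^+$ as $s\downarrow0$. We have $G_s\ge-|\gamma|$ and $G_s(0)\to c$. So if $c=\infty$, the expected time at $0$ vanishes.

If $c<\infty$, then $G_s$ is uniformly bounded by \eqref{sub}. Gaussian tail bounds show that $G_s(y)\to\gamma1_{\{y>0\}}$ for $y\ne0$. Passing to the limit in \eqref{dynkin} gives the martingale in \eqref{mp}. Also $c-\gamma=\lim t^{-1}\E_0Y_t^-\ge0$, so $\E_0|Y_t|=O(t)$. Thus $Y$ cannot behave like a Brownian motion near $0$, and we must be in the second case of Lemma \ref{bracket} with $d=0$.
\end{proof}

Howitt and Warren \cite{HW09a} showed that \eqref{mp} determines the law of a pair of Brownian motions with drifts $\beta,\beta'$. (After its time at $0$ is removed, $Y$ is a skew Brownian motion with drift. The sum $X+X'$ is orthogonal to $Y$, and its bracket is determined by $Y$.) We extend this to webs. Sun and Swart \cite{SS08} treat the left-right web in a similar way.

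\begin{lem}\label{law}
\begin{enumerate}
\item[(a)] If, in a finite homogeneous coupling, all brackets between paths of different webs vanish, then the webs are mutually independent. Every martingale in their filtration is continuous.
\item[(b)] If $c<\infty$, the law of $(\W,\W')$ is determined by $\beta$, $\beta'$ and $c$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Markov property it is enough to consider finitely many paths with a common starting time. By induction on their number, it is enough to determine their law until two paths of the same web meet. In case (a) they are independent Brownian motions until then, by L\'evy's characterization.

In case (b), consider a configuration in which paths of the same web are at distinct positions. It has a neighborhood in which the paths fall into fixed blocks at distinct positions. Each block is a single path, or a pair with one path from each web. By localization of martingale problems \cite[Section 4.6]{EK86}, it suffices to prove the following: blocks that solve their own martingale problems in a common filtration, with zero brackets between blocks, are independent.

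The problem for each block is well posed. By the Jacod--Yor theorem \cite[Chapter V]{RY99}, every bounded functional of a block is therefore its mean plus a stochastic integral against the martingale parts of its paths. Integrals for different blocks are orthogonal, so the expectation of a product factorizes.

In case (a) the same representation applies to any finite collection of paths. It shows that $\E[F\mid\F_t]$ is continuous when $F$ depends on finitely many paths. Such $F$ are dense in $L^1$, and Doob's inequality extends continuity to all martingales.
\end{proof}

\begin{prop}\label{two}
Either $\W$ and $\W'$ are independent, or there is a unique $d$ such that $\W$ and the shift of $\W'$ by $-d$ have the law of a marking.
\end{prop}

\begin{proof}
If the brackets vanish, apply Lemma \ref{law}(a). Otherwise shift $\W'$ so that $d=0$ in Lemma \ref{bracket}. Then $Y$ spends positive time at $0$ for some starting point, so $c<\infty$ by Lemma \ref{loctime}. Consider the marking of $\W$ with $c_-=c$ and $c_+=c-\gamma$. It is a homogeneous coupling with the same drifts. By Proposition \ref{rates} it has the same value of $c$. Lemma \ref{law}(b) shows that the two laws agree.
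\end{proof}

\subsection{Local Intensities on $(1,2)$ Points}\label{p-germ}

\begin{lem}\label{germ}
Let $\Lambda\le C\ell$ be a random measure that is a function of a web $\W$ and is covariant under translations. Suppose that its restriction to each strip $\R\times(s,t)$ is determined by $\W$ in that strip. Then $\Lambda=\theta_-\ell_-+\theta_+\ell_+$ for two constants $\theta_\pm$.
\end{lem}

\begin{proof}
We may assume that $\W$ is standard. We treat the restriction $\Lambda_-$ of $\Lambda$ to parity $-$; the other parity is symmetric. Let $B$ start at the origin and $\hat B_y$ at $(y,t)$.

The function $t\mapsto\int\E\,\Lambda_-(B\cap\hat B_y)\,dy$ is additive. To see this, split the strip at an intermediate time, and use (H1), (H2) and the invariance of Lebesgue measure for the dual path. So the function equals $\theta t$ for some $\theta\ge0$. Put
$$D=(\Lambda_--\theta\ell_-)(B\cap\hat B_y).$$
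By \eqref{mass}, $\int\E D\,dy=0$. We will show that $\int\E D^2dy=0$.

Let $\delta=t/n$ and $u_k=k\delta$. Write $D=\sum_kD_k$, where $D_k$ is the contribution of the times in $(u_k,u_{k+1})$. The variable $D_k$ is a function of $B(u_k)$, of $\hat B_y(u_{k+1})$ and of the web in that strip. It is bounded by a constant times the corresponding mass of $\ell_-$. The description in Subsection \ref{p-rates} gives
\begin{equation}\label{diag}
\int\E|D_k|\,dy\le C\delta,\qquad
\int\E D_k^2\,dy\le C\int_0^\infty\E\big[((\sqrt2M_\delta-a)^+)^2\big]da\le C\delta^{3/2}.
\end{equation}

For the cross terms, consider the case $t=\delta$ and define a function $g$ on $(0,\infty)$ by requiring, for all bounded $\chi$,
$$\int\E\big[D\,\chi(\hat B_y(0))\big]dy=\int_0^\infty\chi(a)g(a)\,da.$$
Then $|g|\le C\lambda_\delta$ and $\int g=0$. In particular $\|g\|_\infty\le C\delta^{1/2}$ and $\int a|g(a)|\,da\le C\delta^{3/2}$.

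Let $P_u$ be the semigroup of the reflected gap process. Its kernel satisfies $|p_u(a,b)-p_u(a,0)|\le Cb/u$. Since $\int g=0$,
\begin{equation}\label{heat}
\|P_ug\|_\infty\le C\min\big(\delta^{1/2},\ \delta^{3/2}/u\big).
\end{equation}

Let $j<k$ and condition on the web up to time $u_{j+1}$. Then $x=B(u_{j+1})$ is known, and $D_j=\psi(\hat B_y(u_{j+1}))$ for a known function $\psi$. We integrate out the later strips from the top down. The strips above $u_{k+1}$ preserve Lebesgue measure for the dual path. Strip $k$ replaces $D_k$ by the weight $g(y'-B(u_k))$, where $y'$ is the position of the dual path at time $u_k$. Between $u_{j+1}$ and $u_k$ the gap is a reflected Brownian motion. Thus the conditional value of $\int D_jD_k\,dy$ is
$$\int_x^\infty\psi(y')\,P_{(k-j-1)\delta}\,g(y'-x)\,dy'.$$
By \eqref{diag} and \eqref{heat}, $|\int\E D_jD_k\,dy|\le C\delta^{3/2}/(k-j)$. Summing over $j$ and $k$ gives
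$$\int\E D^2dy\le Cn\,\delta^{3/2}(1+\log n),$$
which tends to $0$ as $n\to\infty$.

So for every strip, and for almost every pair of starting points on its two sides, $\Lambda_-$ and $\theta\ell_-$ almost surely give the same mass to the intersection of the two paths. Now take a contact set $B\cap\hat B$, and rational times $u<v$ strictly between its starting times. The pair $(B(u),\hat B(v))$ has a density and is independent of the web in the strip $(u,v)$. Hence the two measures agree on the part of the contact set with times in $(u,v)$. They therefore agree on every contact set.
\end{proof}

\subsection{Proofs of Theorem \ref{main} and Its Corollaries}\label{p-main}

\begin{proof}[Proof of Theorem \ref{main}]
{\bf Reference webs.} Choose a maximal set $I_0\subset I$ of pairwise independent webs. By Lemma \ref{law}(a) they are mutually independent. For each $i\notin I_0$ choose $r(i)\in I_0$ such that $\W^i$ and $\W^{r(i)}$ are dependent. Shift $\W^i$ as in Proposition \ref{two}; this preserves (H1) and (H2).

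The pair $(\W^{r(i)},\W^i)$ now has the law of a marking. Sample its set of switched points $S_i$ from the conditional law given these two webs, conditionally independently of everything else. Then $\W^i$ is obtained from $\W^{r(i)}$ by switching $S_i$.

In a marking, the restrictions of both webs and the marks to disjoint strips are independent. So the conditional law of $S_i$ is a product over strips, and each factor depends only on the webs in its own strip. The family enlarged by the sets $S_i$ therefore still satisfies (H1) and (H2).

For $r\in I_0$ and a nonempty set $J\subset\{i:r(i)=r\}$, let $S_J$ be the set of points that belong to $S_i$, among these indices, exactly for $i\in J$.

{\bf Intensities.} Let $\Lambda_J$ be the conditional mean measure of $S_J$ given $\W^r$. It is bounded by a multiple of the local time measure $\ell^r$ of $\W^r$. By (H1) and (H2) it satisfies the other hypotheses of Lemma \ref{germ}. Hence $\Lambda_J=\theta_{J,-}\ell^r_-+\theta_{J,+}\ell^r_+$.

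Let $\G$ be generated by all the reference webs. We claim that $\Lambda_J$ is also the conditional mean measure of $S_J$ given $\G$. Fix a contact set $K$ of $\W^r$, and let $K_t$ be its part up to time $t$. Put
$$U_t=\E\big[\#(S_J\cap K_t)\mid\G\big]-\Lambda_J(K_t).$$
Given $\W^r$, an increment of $U$ is centered and depends only on the other reference webs in the same strip. So $U$ is a martingale of finite variation in the filtration of those webs. It is continuous by Lemma \ref{law}(a), and hence it vanishes.

{\bf The Poisson property.} Restrict all the sets $S_J$ to finitely many contact sets. View the result as a finite point process in time, where each point is labeled by its position and by $J$. Given $\G$, this process has independent increments by (H2). It has no fixed atoms, because its intensity is diffuse in time.

It also has no simultaneous points. Within one class, this is because no two $(1,2)$ points share a time. For different classes, the contact times of one reference web form a Lebesgue null set that is independent of the other. The expected local time measure of a contact set is absolutely continuous in time. So the times of these contacts almost surely have zero intensity for the other class.

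A point process with these three properties is Poisson \cite[Chapter 12]{Ka02}. Thus, given $\G$, the sets $S_J$ are independent Poisson sets with intensities $\Lambda_J$. Give mass $\theta_{J,\pm}$ to the pattern that has $\sigma_r=\pm$ and differs from $\sigma_r$ exactly on $J$. Each class is then the marking with this pattern measure, and the classes are independent.

{\bf Uniqueness.} By Proposition \ref{rates} and Lemma \ref{loctime}, any two webs of a marking are dependent and have $d=0$. This identifies the partition and the relative shifts. Proposition \ref{rates} identifies the pattern measures.
\end{proof}

We record what this gives for an exchangeable pair of standard webs. Exchanging the webs replaces $d$ by $-d$, so $d=0$. By \eqref{drift} we have $c_-=c_+$. Therefore:
\begin{equation}\label{exch}
\text{an exchangeable homogeneous pair has the law of }(\W(0),\W(s))\text{ for some }s\in[0,\infty].
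\end{equation}
We call $s$ the \emph{parameter} of the pair. By \eqref{rate}, $s=\lim_{t\downarrow0}\E_0|Y_t|/(2t)$. Dividing space by $K$ and time by $K^2$ multiplies the parameter by $K$.

Let $F$ be the arctangent of the position at time $1$ of the path from the origin, and let
$$\Gamma(s)=\E\big[F(\W(0))F(\W(s))\big].$$
By Proposition \ref{known}(c) and the spectral theorem, $\Gamma$ is completely monotone. By \eqref{mp}, $\E_0|Y_1|=2s\,\E_0\langle X,X'\rangle_1$. This gives $\Gamma(0)-\Gamma(s)\le Cs$. It also shows that the bracket tends to zero as $s\to\infty$, so $\Gamma(s)\to0=\Gamma(\infty)$. Hence $\Gamma$ is a strictly decreasing homeomorphism from $[0,\infty]$ onto $[0,\Gamma(0)]$, and $0<-\Gamma'(0)<\infty$.

\begin{proof}[Proof of Corollary \ref{unique}]
(a) For small $\tau$ the pair $(\W^0,\W^\tau)$ is dependent, by continuity. Its transition kernel is therefore that of the DyBW at some time $c(\tau)$, followed by a shift $d(\tau)$. By the Markov property and Proposition \ref{known}(c), this holds for all $\tau$, and $c$ and $d$ are additive. Both tend to zero with $\tau$, so both are linear.

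(b) Here $\E_0Y_t^-=0$, so $c=\gamma<\infty$. The pair is thus the marking with $c_-=\gamma$ and $c_+=0$. When $\gamma>0$, \eqref{mp} is the equation of the left-right web \cite{SS08}.

(c) By exchangeability there is one class and all shifts vanish. Let $\theta(k,l)$ be the left side of the formula. Pattern measures are consistent under projection, so $\theta(k,l)=\theta(k+1,l)+\theta(k,l+1)$. Hausdorff's moment theorem gives $\nu$, as in \cite{HW09b}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{simple}]
Let $\G$ be generated by the factor. Take two copies of the web that are conditionally independent given $\G$. The conditional law factorizes over strips, so the copies form an exchangeable homogeneous pair. By \eqref{exch}, $\E[\,\cdot\mid\G]$ is the transition operator of the DyBW at some time $s\in[0,\infty]$. This operator is idempotent, so $\Gamma(2s)=\Gamma(s)$. Hence $s=0$ or $s=\infty$.
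\end{proof}

\subsection{Proof of Theorem \ref{pair}}\label{p-pair}

Consider finitely many systems $\W_N^{\tau}$, where the dynamical times may depend on $N$. By (U1), along a subsequence the paths from all rational points converge jointly, and they generate a family of webs. Again by (U1), paths from nearby starting points are close with high probability. So paths from all convergent starting points converge along the same subsequence.

Invariance under $\Z^2$ then gives (H1). Assumption (U2) gives independence for strips at positive distance. The $\sigma$-field of a strip is generated by its interior, so (H2) follows. Thus \emph{every subsequential limit is a homogeneous coupling}. Since the resampling dynamics is reversible, \eqref{exch} proves (a).

Let $\Gamma_N(\tau)=\E[F(\W_N^0)F(\W_N^\tau)]$. The resampling dynamics is reversible with spectral gap one. So $\Gamma_N$ is continuous, decreasing and convex, with $\Gamma_N(0)\to\Gamma(0)$ and $\Gamma_N(\tau)\le Ce^{-\tau}+o(1)$. For large real $N$ define $\tau_N$ by $\Gamma_N(\tau_N)=\Gamma(1)$. The numbers $\tau_N$ are bounded. By (a), $(\W_N^0,\W_N^{\tau_N})$ converges to $(\W(0),\W(1))$.

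Along a subsequence, the pair at dynamical time $a\tau_N$ has a limiting parameter $\theta(a)$ for each rational $a>0$, with $\theta(1)=1$. Viewed at scale $\delta N$, the same pair has parameter $\delta\theta(a)$. So $a\mapsto\Gamma(\delta\theta(a))$ is convex for every $\delta>0$. Subtract this function from $\Gamma(0)$, divide by $\delta$ and let $\delta\downarrow0$. This shows that $\theta$ is concave. As $\theta\ge0$, we get $\theta(1/K)\ge1/K$ for every integer $K\ge1$.

At scale $(K+1)N$ and dynamical time $\tau_N/K$, every limiting parameter is therefore at least $(K+1)/K>1$. Hence
$$\tau_{(K+1)N}\le\tau_N/K\qquad\text{for all large }N.$$
Iterating gives $\limsup\log\tau_N/\log N\le-\log K/\log(K+1)$. Letting $K\to\infty$ proves (b).

If $\tau\ge N^{-1+\epsilon}$, then for each $\delta>0$ we have $\tau\ge\tau_{\delta N}$ for large $N$. The limiting parameter is thus at least $1/\delta$, which proves (c). \qed

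\subsection{Proofs of Theorem \ref{dyn} and Corollary \ref{dsf}}\label{p-dyn}

Let $X^0$ and $X^\tau$ be the paths from the origin in $\omega^0$ and $\omega^\tau$. Put $Y=X^\tau-X^0$, $h(t)=\E|Y(t)|$ and $p=1-e^{-\tau}$. Below, $\tau$ is small and times are integers not exceeding $\tau^{-3}$. Let $r=\lceil\log^K(1/\tau)\rceil$ with $K$ large, and let $\rho=20r^2$. We write $A\lesssim B$ if $A\le\rho^CB$ for a constant $C$.

Every environment used below consists of i.i.d.\ inputs with the original law. In each of them, the statements (P2) hold for all paths starting within distance $\tau^{-10}$ of the origin, outside an event whose probability is smaller than every power of $\tau$. Applying (P2) with larger values of $r$ gives polynomial moment bounds for the paths. It also shows that the inputs farther than $\tau^{-10}$ have a total effect smaller than every power of $\tau$. We omit these errors. In particular, we treat a path on $[u,v]$ as a function of the rows in $[u-r,v+r]$.

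By (P1), translation invariance and (P3), for integers $y\ge0$ and $t\ge1$,
\begin{equation}\label{gap}
\E\big|X_{y,0}(t)-X(t)\big|=y,\qquad \P\big(X_{y,0}(t)\ne X(t)\big)\le C(y+\rho)\,t^{-1/2}.
\end{equation}
We will often \emph{restart} a path at a time $v$. Let $x$ be the integer part of its position at time $v-3r$. Then $x$ is independent of the paths that start at time $v$. After time $v$ the given path lies between $X_{x-\rho,v}$ and $X_{x+\rho,v}$. By \eqref{gap}, its mean distance from $X_{x,v}$ is at most $2\rho$ at every later time.

\medskip
{\bf Step 1. One input.} Let $w=(w_1,w_2)$. Define
$$N_w=\{|X(w_2-3r)-w_1|\le6r^2\},\qquad
G_w(t)=X_{w_1+\rho,\,w_2+3r}(t)-X_{w_1-\rho,\,w_2+3r}(t).$$
Here $X(u)=0$ for $u<0$, and $G_w(t)=2\rho$ for $t\le w_2+3r$. The event $N_w$ depends on rows below $w$, and $G_w$ depends on rows above $w$.

By (P2), resampling $\omega_w$ has no effect unless $N_w$ holds. In that case the old and new paths both lie between the two paths that define $G_w$. Thus
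\begin{equation}\label{one}
|\Delta_w(t)|\le1_{N_w}G_w(t).
\end{equation}
At most $\rho$ of the events $N_w$ in a given row can occur, and only the rows in $[-r,t+r]$ matter. By \eqref{gap}, each such row contributes $\lesssim1$ to $\mathcal I(t)$. It contributes $\lesssim(1+(t-w_2)^+)^{-1/2}$ to $\sum_w\P(\Delta_w(t)\ne0)$. Changing the inputs one at a time, we get
\begin{equation}\label{crude}
h(t)\le p\,\mathcal I(t)\lesssim\tau t,\qquad \P(Y(t)\ne0)\lesssim\tau\sqrt t .
\end{equation}
In the same way, replacing $\omega^0$ by $\omega^\tau$ only in the rows above $t-u$ changes $X(t)$ with probability $\lesssim\tau\sqrt u$.

\medskip
{\bf Step 2. Two inputs.} We claim that
\begin{equation}\label{second}
0\le p\,\mathcal I(t)-h(t)\lesssim\tau^2t^{3/2}.
\end{equation}
Pass from $\omega^0$ to $\omega^\tau$ one input at a time, in order of decreasing rows. Let $a_w$ be the change in $X(t)$ at step $w$. Then $Y(t)=\sum_wa_w$ and $\sum_w\E|a_w|=p\,\mathcal I(t)$. For any real numbers,
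$$\Big|\sum_wa_w\Big|\ge\sum_w|a_w|-2\sum_{\{w,w'\}}\min(|a_w|,|a_{w'}|).$$

Let $w\ne w'$ with $w_2\le w_2'$. Let $\varepsilon_w$ be the indicator that $w$ has been resampled by time $\tau$. We use \eqref{one}, with the events $N$ computed in $\omega^0$ and the gaps $G$ computed in $\omega^\tau$. A gap that has closed stays closed, so
$$\min(|a_w|,|a_{w'}|)\le\varepsilon_w\,1_{N_w}\,1_{\{G_w(w_2'-3r)\ne0\}}\cdot\varepsilon_{w'}\,1_{N_{w'}}\,G_{w'}(t).$$
The factors $\varepsilon_{w'}$ and $G_{w'}(t)$ are independent of each other and of the rest, with means $p$ and $2\rho$. Take these expectations, sum over $w_1'$, and then sum over $w_1$ as in Step 1. A pair of rows contributes $\lesssim\tau^2(1+w_2'-w_2)^{-1/2}$. Summing over pairs of rows proves \eqref{second}.

\medskip
{\bf Step 3. Near additivity in time.} Let $g(y)=\E|X^\tau_{y,0}(s)-X^0_{0,0}(s)|$. Then $g(0)=h(s)$. By Jensen's inequality and \eqref{gap}, $|y|\le g(y)\le|y|+h(s)$.

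Restart both $X^0$ and $X^\tau$ at time $v$. This shows that $h(v+s)$ is within $C\rho$ of
$$\E\,g\big(\lfloor X^\tau(v-3r)\rfloor-\lfloor X^0(v-3r)\rfloor\big).$$
Since $|h(v)-h(v-3r)|\le C\rho$, we obtain
\begin{equation}\label{add}
h(s)\,\P\big(Y(v-3r)=0\big)-C\rho\ \le\ h(v+s)-h(v)\ \le\ h(s)+C\rho .
\end{equation}

\medskip
{\bf Step 4. The constant $\iota$.} Let $u$ be large, let $u\le v\le2u$, and choose $\tau=u^{-4/5}$. Combining \eqref{crude}, \eqref{second} and \eqref{add} gives
$$|\mathcal I(u+v)-\mathcal I(u)-\mathcal I(v)|\lesssim\tau^{-1}+\tau u^{3/2}.$$
The left side does not involve $\tau$, so it is $O(u^{5/6})$.

It follows that $f(u)=\lim_k2^{-k}\mathcal I(2^ku)$ exists and that $f(u)=\mathcal I(u)+O(u^{5/6})$. Moreover $f(u+v)=f(u)+f(v)$ whenever $u\le v\le2u$. By induction $f(u)=\iota u$ with $\iota=f(1)$. Therefore
$$\mathcal I(u)=\iota u+O(u^{5/6}).$$

Suppose $\iota=0$. With $\tau=\tau_N$ from Theorem \ref{pair}(b), we would have $h(N^2)\le C\tau_NN^{5/3}=o(N)$. This contradicts that theorem. So $\iota>0$.

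\medskip
{\bf Step 5. A sharp bound on separation.} From now on $s=\lfloor\tau^{-5/4}\rfloor$. By \eqref{second} and Step 4,
\begin{equation}\label{block}
h(s)=(\iota+o(1))\,\tau s,\qquad\text{and hence }\rho=o(h(s)).
\end{equation}
We claim that, uniformly in $t$,
\begin{equation}\label{sharp}
\P(Y(t)\ne0)\le C\tau\sqrt t+o(1).
\end{equation}

Pass from $\omega^0$ to $\omega^\tau$ in bands of $s$ rows. By Step 1, the negative rows and the rows above $t-2s$ change $X(t)$ with probability $\lesssim\tau\sqrt s=o(1)$.

Consider a band $[v,v+s)$ with $v\le t-2s$, and the two environments that differ only in this band. Their paths agree until time $v-3r$. Restart both from this common position at time $v+3r$; the enclosing paths at distance $2\rho$ have mean gap $O(\rho)$. This shows that their mean distance at time $v+s-3r$ is at most $h(s)+C\rho$.

From time $v+s+3r$ on, both paths lie between two paths that use only the rows above the band. The starting points of these two paths are determined by the earlier rows and are at mean distance at most $h(s)+C\rho$. By \eqref{gap} and \eqref{block}, the band changes $X(t)$ with probability at most $C\tau s\,(t-v)^{-1/2}$. Summing over the bands proves \eqref{sharp}.

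\medskip
{\bf Step 6. Conclusion.} Fix $a,u>0$, and let $\tau=a/N$ and $t=\lfloor uN^2\rfloor$. Sum \eqref{add} over consecutive blocks of length $s$, using \eqref{block} and \eqref{sharp}. The last, incomplete block contributes $o(N)$. We get
$$\iota au\,(1-Ca\sqrt u)-o(1)\ \le\ h(t)/N\ \le\ \iota au+o(1).$$
By (P3), $Y(t)/N$ is uniformly integrable. Let $N\to\infty$ and then $u\downarrow0$. This shows that every subsequential limit of $(\W_N^0,\W_N^{a/N})$ has parameter $\iota a/(2\varsigma)$.

Now fix $s_0<\dots<s_m$ and take a subsequential limit of the systems at dynamical times $2\varsigma s_k/(\iota N)$. It is a homogeneous coupling by Subsection \ref{p-pair}. By stationarity, the pair $(i,j)$ has parameter $|s_i-s_j|$. Theorem \ref{main} shows that the limit is a marking, with
$$\Theta(\sigma_i=+,\ \sigma_j=-)=|s_i-s_j|\qquad\text{for all }i\ne j.$$
In particular $\sum_k\Theta(\sigma_{k-1}\ne\sigma_k)=\Theta(\sigma_0\ne\sigma_m)$. So $\Theta$ is carried by patterns with exactly one change of sign. Each of the two patterns that change between $k-1$ and $k$ has mass $s_k-s_{k-1}$. This is the pattern measure of $(\W(s_0),\dots,\W(s_m))$. \qed

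\begin{proof}[Proof of Corollary \ref{dsf}]
The forest is planar, which gives (P1). An edge is determined by the Poisson points in the half-disc whose radius is that edge. Outside an event of the probability allowed in (P2), two things hold in the relevant region. All edges are shorter than $r/10$. Every horizontal segment of length $r/10$ at an integer time is crossed by an edge that spans the next unit of time. The second statement holds because such an edge can be forced by a local configuration of positive probability, independently in well separated boxes. Other paths cannot cross these edges, which gives (P2)(a). The bound on edge lengths gives (b) and (c).

Coupier, Saha, Sarkar and Tran \cite{CSST21} prove convergence to the BW, which gives (U1). Their renewal decomposition of a path has i.i.d.\ symmetric increments with finite moments, so its second moment at time $t$ is $O(t)$. They also prove that paths from deterministic points at distance $y$ are distinct at time $t$ with probability at most $C(1\vee y)\,t^{-1/2}$. By (P2), our paths $X$ and $X_{y,0}$ are enclosed by two of theirs, started at distance $\log^Ct$ farther out, except with probability $O(t^{-10})$. This gives (P3).
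\end{proof}

\subsection{Proof of Theorem \ref{array}}

As in Subsection \ref{p-pair}, every subsequential limit is a homogeneous coupling. The rescaled paths $X^i$ from the origin have bounded variance and are tight. So they are uniformly integrable, and $|\E\,\Phi^i(0)|\le C/N$.

First we bound the probability that two types have separated by time $u$. Follow type $i$ for $v$ steps and type $j$ afterwards, and increase $v$ one step at a time. Each increase creates a gap of mean $\E|\Phi^i(0)-\Phi^j(0)|\le C/N$. By monotonicity, a gap of size $k$ survives $n$ more steps with probability at most $Ck(1+n)^{-1/2}$. Hence
$$\P\big(X^i(u)\ne X^j(u)\big)\le C\sqrt u/N .$$

Let $Z(u)=\max_{a\in A\cup\{j\}}X^a(u)-X^j(u)$ and $b_N=N\,\E(\max_{a\in A}\Phi^a(0)-\Phi^j(0))^+$. By monotonicity, the conditional mean of an increment of $Z$ is at most $b_N/N$. It equals $b_N/N$ when all the paths coincide, and it is always at least $-C/N$. Summing over the first $\lfloor tN^2\rfloor$ steps gives
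$$b_Nt-Ct^{3/2}-o(1)\ \le\ \frac1N\,\E Z(\lfloor tN^2\rfloor)\ \le\ b_Nt .$$
Divide by $\varsigma t$, let $N\to\infty$, and then let $t\downarrow0$. In the limiting coupling, the left side of \eqref{rate} equals $b(A,j)$.

These rates are finite. By Lemma \ref{loctime}, all pairs are therefore dependent and have no shift. Theorem \ref{main} and Proposition \ref{rates} identify the limit. \qed

\end{document}
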